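\documentclass[12pt]{article}
\usepackage{amssymb,amsthm}
\usepackage[leqno]{mathtools}
\usepackage[margin=1in]{geometry}

\newcommand\Tr{\operatorname{Tr}}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bE{{\mathbb E}}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cI{{\mathcal I}}
\newcommand\cN{{\mathcal N}}
\newcommand\cR{{\mathcal R}}
\newcommand\cT{{\mathcal T}}
\newcommand\cV{{\mathcal V}}
\newcommand\sfa{{\mathsf a}}
\newcommand\sfb{{\mathsf b}}
\newcommand\sfe{{\mathsf e}}
\newcommand\sfN{{\mathsf N}}
\newcommand\dG{{\rm d}\Gamma}
\newcommand\HF{{\rm HF}}
\newcommand\db{\,{\mathchar'26\mkern-12mu d}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
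\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\pt{\refstepcounter{subsubsection}\paragraph{\thesubsubsection}}

\begin{document}

\title{Dirac Energy and Correlation Energy of the Electron Gas\\
in a Magnetic Field of Arbitrary Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
I prove three-term asymptotics, as the density $\rho\to\infty$, for the ground state energy of the three-dimensional Coulomb electron gas in a constant magnetic field $B$. They hold in the thermodynamic limit, uniformly in $B\ge0$. The second term is the Dirac energy. The third one is the correlation energy; it exceeds the second when $B\gg\rho^{3/4}\log\rho$, and there it obeys the $\rho^{5/4}$ law of Keldysh and Onishchenko.
\end{abstract}

\section{Introduction}\label{s-intro}

In multiparticle quantum theory the indirect part of the Coulomb energy is usually replaced by minus the \emph{Dirac energy}
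\begin{equation}
\frac12\iint |e(x,y,\tau)|^2\,|x-y|^{-1}\,dx\,dy,
\end{equation}
where $e(x,y,\tau)$ is the kernel of the spectral projector of a one-particle operator. Ivrii \cite{Iv1} studied the semiclassical asymptotics of such expressions for two-dimensional magnetic Schr\"odinger operators. I consider the multiparticle question behind that work: is this replacement correct in a magnetic field, and what is its error? I answer it for the three-dimensional electron gas.

Let $A=\bigl(\boldsymbol\sigma\cdot(D-\mathbf A)\bigr)^2$, $\mathbf A=(0,Bx_1,0)$, be the Pauli operator on the torus $(\bR/L\bZ)^3$, with $BL^2\in2\pi\bZ$ and magnetic periodic boundary conditions. The gas in a neutralizing background is described by
\begin{equation}
H=\sum_{j=1}^N A_j+\sum_{i<j}G(x_i-x_j),\qquad
G(x)=L^{-3}\sum_{k\ne0}v(k)e^{ik\cdot x},\qquad v(k)=\frac{4\pi}{|k|^2},
\end{equation}
acting on antisymmetric spinor functions. Let $\cE^+(\rho,B)$ and $\cE^-(\rho,B)$ be the upper and lower limits of $L^{-3}\inf\operatorname{Spec}H$ as $L\to\infty$, $N/L^3\to\rho$. Define $\cE^\pm_\HF$ in the same way, minimizing over all Slater determinants only.

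From now on $e(x,y,\tau)$ refers to $A$ in $\bR^3$, and $\tau$ is fixed by $\tr e(x,x,\tau)=\rho$. The kinetic and Dirac energies per unit volume are
\begin{equation}
\cT=\int_0^\tau\tau'\,d\tr e(0,0,\tau'),\qquad
\cD=\frac12\int\tr|e(x,0,\tau)|^2\,|x|^{-1}\,dx .
\end{equation}
One has $\cD\asymp\rho^{4/3}$ for $B\lesssim\rho^{2/3}$. If only the lowest Landau level is occupied, then (see \cite{DG})
\begin{equation}
\cT=\frac{4\pi^4\rho^3}{3B^2},\qquad
\cD=\frac{\pi\rho^2}{B}\Bigl(\log\frac{B^3}{\rho^2}+O(1)\Bigr).
\label{e-DG}
\end{equation}

The main result (Theorem \ref{t-main}) is that, as $\rho\to\infty$, \emph{uniformly with respect to $B\in[0,\infty)$},
\begin{align}
\cE^\pm&=\cT-\cD-\rho^{5/4}\,\Phi\bigl(2\pi^2\rho^{3/4}/B\bigr)+o(\rho^{5/4}),\label{e-main}\\
\cE^\pm_\HF&=\cT-\cD+o(\rho^{5/4}).\label{e-mainHF}
\end{align}
Here
\begin{gather}
\Phi(\kappa)=\frac1{(2\pi)^4}\int_{\bR^3}\int_0^\infty
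\Bigl(v\chi_\kappa-\log(1+v\chi_\kappa)\Bigr)\,d\omega\,dk,\label{e-Phi}\\
\chi_\kappa(k_3,\omega)=\frac1{4\kappa k_3}
\log\frac{\omega^2+(k_3^2+2\kappa k_3)^2}{\omega^2+(k_3^2-2\kappa k_3)^2}.\notag
\end{gather}
The function $\Phi$ is positive and extends continuously to $[0,\infty]$, with
\begin{equation}
\Phi(\infty)=0,\qquad \Phi(0)=\frac{2^{19/4}\pi^{3/4}}{5\,\Gamma(1/4)^2}=0.966\ldots
\label{e-Phi0}
\end{equation}
So the Dirac energy is the leading correction to $\cT$ if and only if $B=o(\rho^{3/4}\log\rho)$. For $B\gg\rho^{3/4}\log\rho$ the leading correction is $-\Phi(0)\rho^{5/4}$. It does not depend on $B$, and no Slater determinant captures any part of it.

For $B=0$ the Dirac term was justified by Graf and Solovej \cite{GS}, building on Bach \cite{Ba}, with a remainder $O(\rho^{4/3-\delta})$. For atoms in a magnetic field the principal term is due to Lieb, Solovej and Yngvason \cite{LSY}, and Ivrii \cite{Iv2} obtained the Dirac correction when the field is not too strong. In the lowest Landau level Hainzl and Seiringer \cite{HS} bounded the indirect energy by a quantity of the order of $\cD$, for states without correlations between different angular momenta.

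Formula (\ref{e-Phi}) is the random phase approximation, which was applied to this problem without proof in \cite{HDG,KO,SV,SO}. The law $\rho^{5/4}$ was predicted by Keldysh and Onishchenko \cite{KO}. Without a magnetic field this approximation has been justified in mean-field scalings, in a fixed volume \cite{BNPSS,CHN} and, as an upper bound for smooth interactions, in the thermodynamic limit \cite{BLPS}. The constant $\Phi(0)$ is twice the constant in Foldy's law for charged \emph{bosons}, proved by Lieb and Solovej \cite{LS,So}. I know of no earlier proof of either the second or the third term of (\ref{e-main}) for $B\gtrsim\rho^{2/3}$.

Two things make the problem difficult. The volume is infinite, so there may be rare regions in which the state is far from the Fermi sea. Also, for very large $B$ the Pauli principle no longer controls the local density.

In Section \ref{s-est} I prove a correlation inequality, estimate the contribution of large momenta and derive (\ref{e-mainHF}). Sections \ref{s-weak}, \ref{s-strong} and \ref{s-int} give the lower estimate for a \emph{weak} ($B\ll\rho^{3/4}$), a \emph{strong} ($B\gg\rho^{3/4}$) and an \emph{intermediate} ($B\asymp\rho^{3/4}$) magnetic field. In Section \ref{s-up} I construct a trial state and prove the main theorem.

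Several tools are borrowed. The uncertainty principle was applied to density fluctuations in \cite{PS}. Boundedness of the hole operators in position space is exploited in \cite{FGHP}, and sliding localization goes back to \cite{CLY,LS}. The comparison of local excitations with bosons is the idea of spin-wave theory \cite{HP}.

\section{Estimates}\label{s-est}

\subsection{Rescaling}

\pt Put $n=\rho^{1/4}$, $b=B\rho^{-1/2}$ and take $\rho^{-1/4}$ as the unit of length. The density becomes $n$, the field becomes $b$, and the Hamiltonian becomes
\[
H=\sum_jA_j+n^{-1}\sum_{i<j}G(x_i-x_j).
\]
Energy densities are now measured in units of $\rho^{5/4}$. I keep the old letters for the rescaled quantities, so the admissible error is $o(1)$ as $n\to\infty$.

The limit $L\to\infty$ always comes first, and I omit terms which vanish in it. Thus I write $N=nL^3$. For a $d$-dimensional momentum, $\int\cdot\db k$ denotes $(2\pi)^{-d}\int\cdot\,dk$ or its Riemann sum $L^{-d}\sum_k$; interactions are set to $0$ at $k=0$. I write $x=(x_\perp,z)$, and $\sfe_k$ is multiplication by $e^{ik\cdot x}$. Further, $\dG(O)=\sum_jO_j$, and $\|\cdot\|_1$, $\|\cdot\|_2$ are the trace and Hilbert--Schmidt norms.

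Let $\kappa=\tau^{1/2}$. Then
\begin{equation}
n=\frac b{2\pi^2}\Bigl(\tau^{1/2}+2\sum_{j\ge1}(\tau-2jb)_+^{1/2}\Bigr)\asymp\kappa(b+\kappa^2),
\label{e-ids}
\end{equation}
with the obvious limit for $b=0$. It is enough to consider sequences along which $n\to\infty$ and $\kappa\to\kappa_0\in[0,\infty]$. If $\kappa_0<\infty$, then $b\to\infty$, only the lowest Landau level is occupied, and $\kappa=2\pi^2n/b$. In all cases $2\pi^2n/b\to\kappa_0$.

Let $P_\delta=1(A\le\tau+\delta^2)$. Its density $n_\delta$ is constant, up to an error exponentially small in $L$. Replacing $\tau$ by $\tau+\delta^2$ increases each square root in (\ref{e-ids}) by at most $\delta$. Hence
\begin{equation}
n_\delta/n\le1+C\delta/\kappa\qquad\text{for }\delta^2\le b+\kappa^2 .
\label{e-nd}
\end{equation}
Put $f_\delta(k)=N^{-1}\|P_\delta\sfe_kP_\delta\|_2^2$. Then $\cD=\frac12\int vf_0\db k$. For $\kappa_0<\infty$,
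\begin{equation}
f_0(k)=e^{-|k_\perp|^2/2b}\bigl(1-|k_3|/2\kappa\bigr)_+ .
\label{e-f0}
\end{equation}
I will use
\begin{equation}
\int f_\delta\db k\le \frac{n_\delta^2}n,\qquad
0\le f_\delta-f_0\le\frac{2(n_\delta-n)}n,\qquad
\int(f_\delta-f_0)\db k_3\le\frac{C\delta n_\delta}n .
\label{e-f}
\end{equation}
The first inequality follows from Parseval's formula. The others follow from
\[
N(f_\delta-f_0)=\Tr P_\delta\sfe_k(P_\delta-P_0)\sfe_{-k}+\Tr P_0\sfe_{-k}(P_\delta-P_0)\sfe_k ,
\]
because at each transverse energy $P_\delta-P_0$ selects a set of longitudinal momenta of measure at most $2\delta$.

\pt\label{p-Phi} Let us examine $\Phi$. With $\epsilon=k_3^2+2\kappa sk_3$ one has
\begin{equation}
\chi_\kappa=\int_{|s|<1,\ |\kappa s+k_3|>\kappa}\frac{\epsilon\,ds}{\epsilon^2+\omega^2},\qquad
\frac1\pi\int_0^\infty\chi_\kappa\,d\omega=S_\kappa:=\min\Bigl(1,\frac{|k_3|}{2\kappa}\Bigr).
\label{e-chi}
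\end{equation}
Here $\epsilon$ runs over an interval of the positive axis whose upper end is at least $k_3^2$. Therefore $\int_0^\infty\chi_\kappa^2\,d\omega=\frac\pi2\iint(\epsilon+\epsilon')^{-1}ds\,ds'\le Ck_3^{-2}$. The inner integral in (\ref{e-Phi}) is thus at most $C\min(vS_\kappa,v^2k_3^{-2})$. By dominated convergence $\Phi$ is continuous on $[0,\infty]$ and $\Phi(\infty)=0$. Also
\[
\Phi(0)=\frac12\int\Bigl(k_3^2+v-\sqrt{k_3^4+2vk_3^2}\Bigr)\db k .
\]
Polar coordinates and $\int_0^\infty(1+x^4-x^2\sqrt{x^4+2})\,dx=2^{-1/4}\mathrm B(\frac34,\frac32)$ give (\ref{e-Phi0}).

Let $g(y)=2\sqrt{y(1+y)}-2y\le2\sqrt y$. Minimizing pointwise and rescaling $k$, one gets for any set $\Omega$, any function $y\ge0$ and any $\theta>0$
\begin{equation}
\int_\Omega\Bigl(\theta k_3^2y-\frac12v\,g(y)\Bigr)\db k\ge-\theta^{-1/4}\Phi(0).
\label{e-foldy}
\end{equation}

\pt\label{p-add} A trial state built from orbitals of bounded energy may lack $o(L^3)$ electrons. Indeed, take a higher spectral subspace of $A$ of dimension $\asymp L^3$, and put the missing electrons into a uniformly random subset of its orthonormal basis. Their kinetic energy is $o(L^3)$, the new exchange terms are non-positive, and the new direct terms vanish because the added density is constant. Applying this to the Fermi sea, we get
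\begin{equation}
\cE^+\le\cE^+_\HF\le\cT-\cD .
\label{e-upHF}
\end{equation}

\subsection{Correlation Inequality}

\pt Consider a state $\psi$, possibly mixed, with the one-particle density matrix $\gamma$. I write $\|X\psi\|^2=\langle X^*X\rangle$. Put
\begin{gather*}
t=L^{-3}\bigl(\Tr(A-\tau)_+\gamma+\Tr(A-\tau)_-(1-\gamma)\bigr)\ge0,\\
X_k=\dG(\sfe_k),\qquad S(k)=N^{-1}\|X_k\psi\|^2\quad(k\ne0),\qquad S(0)=0 .
\end{gather*}
The kinetic energy density is $\cT+t$. The state may be averaged over translations along $z$ and over the magnetic translations of the torus, since this changes neither $t$ nor $S$. So I assume that it is invariant under them.

Let $\Lambda=n^{3/5}$ and $v_\Lambda=v-4\pi(|k|^2+\Lambda^2)^{-1}$. The Yukawa potential is positive and its integral is $4\pi\Lambda^{-2}$. Therefore replacing $v$ by $v_\Lambda$ costs at most $2\pi n\Lambda^{-2}=o(1)$ in a lower estimate, and
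\begin{equation}
L^{-3}\langle H\rangle\ge\cT-\cD+t+\cI(\bR^3)-o(1),\qquad
\cI(\Omega):=\frac12\int_\Omega v_\Lambda(S-1+f_0)\db k .
\label{e-red}
\end{equation}
So the lower estimate in (\ref{e-main}) will follow from
\begin{equation}
t+\cI(\bR^3)\ge-\Phi(\kappa_0)-o(1).
\label{e-goal}
\end{equation}

\pt Let $X$ be a normal operator, $0\le\lambda\le1$ and $r\ge0$. Suppose that
\begin{equation}
\|Y^*\psi\|^2=y,\qquad\|Y\psi\|^2\le\lambda+y,\qquad\Re\langle[X^*,Y]\rangle\ge\lambda-r .
\label{e-hyp}
\end{equation}
By the Cauchy inequality $\lambda-r\le\|X\psi\|(\sqrt{\lambda+y}+\sqrt y)$. Squaring gives
\begin{equation}
\|X\psi\|^2\ge(\sqrt{\lambda+y}-\sqrt y)^2-2r\ge\lambda-g(y)-2r .
\label{e-unc}
\end{equation}

Next, let $F$ be of finite rank. In terms of fermionic annihilation operators $\sfa$,
\[
\dG(F\sfe_{-k}F')=\int e^{-ik\cdot x}\sum_\sigma\sfa^*(F\delta_{x\sigma})\,\sfa(F'^*\delta_{x\sigma})\,dx .
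\]
Parseval's formula and $\|\sfa^*(u)\|=\|u\|$ imply
\begin{equation}
\int\|\dG(F\sfe_{-k}F')\psi\|^2\db k\le\sup_x\tr(F^*F)(x,x)\cdot\Tr F'\gamma F'^* .
\label{e-pauli}
\end{equation}

\begin{proposition}\label{p-corr}
Let $P=P_\delta$, $Q=1-P$, $\nu=N^{-1}\Tr\gamma Q$ and $y(k)=N^{-1}\|\dG(P\sfe_{-k}Q)\psi\|^2$. Then for $k\ne0$
\begin{equation}
S\ge1-f_\delta-g(y)-3\nu-4(\nu f_\delta)^{1/2}.
\label{e-corr}
\end{equation}
Moreover,
\begin{equation}
\nu\le\frac t{n\delta^2},\qquad
\int(y+\nu f_\delta)\db k\le2\Bigl(\frac{n_\delta}n\Bigr)^2\frac t{\delta^2}.
\label{e-y}
\end{equation}
\end{proposition}

\begin{proof}
Put $X=N^{-1/2}X_k$, $Y=N^{-1/2}\dG(Q\sfe_kP)$ and $P_\pm=\sfe_{\pm k}P\sfe_{\mp k}$. Then
\begin{align*}
N[Y^*,Y]&=\dG(P-PP_-P-QP_+Q),\\
N[X^*,Y]&=N[Y^*,Y]-\dG(QP_-P+QP_+P).
\end{align*}
The number $\lambda=N^{-1}\Tr\gamma(P-PP_-P)$ lies in $[0,1]$ and is at least $1-\nu-f_\delta$. Also
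$|\Tr\gamma QP_\pm P|\le\|\gamma Q\|_2\|P_\pm P\|_2\le N(\nu f_\delta)^{1/2}$.
So (\ref{e-hyp}) holds with $r=\nu+2(\nu f_\delta)^{1/2}$, and (\ref{e-unc}) gives (\ref{e-corr}). Estimates (\ref{e-y}) follow from $(A-\tau)_+\ge\delta^2Q$, (\ref{e-pauli}) and (\ref{e-f}).
\end{proof}

\subsection{Outer Zone}

Assume that $\kappa\ge n^{-1/3}$. Consider the zone $\{q<|k|\le2q\}$ with $q\ge1$, and put $s=q^{-1/4}$. In this zone $\int v^2\db k\le C/q$ and $\int v_\Lambda\db k\le C\min(q,\Lambda^2/q)$.

If $\kappa\ge s$, take $\delta=s$. Then $n_\delta\le Cn$. By (\ref{e-f}), replacing $f_\delta$ by $f_0$ costs $Cs$. By (\ref{e-y}) and the Cauchy inequality, the terms $g(y)$ and $(\nu f_\delta)^{1/2}$ cost $Cq^{-1/2}s^{-1}t^{1/2}=Cq^{-1/4}t^{1/2}$.

If $\kappa<s$, take $\delta=\min(s,\kappa/s)$. Then $n_\delta\le Cn/s$, and $|D_3|<2s$ on the range of $P_\delta$. For $|k_3|\le4s$ use $S\ge0$, at the cost $Cs$. For $|k_3|>4s$ one has $f_\delta=0$, and in the definition of $y$ the projector $Q$ can be replaced by $1(|D_3|\ge2s)\le s^{-2}(A-\tau)_+$. By (\ref{e-pauli}) the integral of $y$ over this part is at most $Cs^{-3}t$. So $g(y)$ costs $Cq^{-1/8}t^{1/2}$.

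In both cases $\nu\le t(q^{1/2}n^{-1}+q^{-1/2}n^{-1/3})$. Summed over dyadic $q$, the term $3\nu$ costs $Ct(\Lambda^{3/2}n^{-1}+\Lambda^{1/2}n^{-1/3})=o(1)t$. This proves

\begin{proposition}\label{p-outer}
Let $\kappa\ge n^{-1/3}$ and $R\ge1$. Then
\[
\cI(\{|k|>R\})\ge-\bigl(CR^{-1/8}+o(1)\bigr)(1+t).
\]
\end{proposition}

Since $\cI(\{|k|\le R\})\ge-CR$, it follows that $t+\cI(\bR^3)\ge t/2-C$. Therefore, \emph{in lower estimates with $\kappa\ge n^{-1/3}$ one may assume that $t\le C$ and consider only the zone $\{|k|\le R\}$ with an arbitrary fixed $R$}.

\subsection{Slater Determinants}

For a Slater determinant (before averaging) $S\ge1-N^{-1}\|\gamma\sfe_k\gamma\|_2^2$. For any projector $P$,
\[
\|\gamma\sfe_k\gamma\|_2\le\|P\sfe_kP\|_2+2\bigl(\Tr\gamma(1-P)\bigr)^{1/2}.
\]
If $\kappa\ge n^{-1/3}$, take $P=P_\delta$ with $\delta=\kappa n^{-1/10}$. Then (\ref{e-nd}), (\ref{e-f}) and (\ref{e-y}) give
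\begin{equation}
n_\delta/n\to1,\qquad f_\delta-f_0=o(1),\qquad\nu\le tn^{-2/15},
\label{e-smalld}
\end{equation}
so that $\cI(\{|k|\le R\})\ge-o(1)$.

If $\kappa<n^{-1/3}$, take $P=1(|D_3|\le s)$ with $s=n^{-1/100}$. Note that
\begin{equation}
N^{-1}\Tr\gamma D_3^2\le\kappa^2+t/n\le n^{-2/3}(1+t).
\label{e-p2}
\end{equation}
Hence $1-S\le4s^{-2}n^{-2/3}(1+t)$ for $|k_3|>2s$. Since $\int v_\Lambda\db k\le C\Lambda$, this zone costs $o(1+t)$. The zone $\{|k_3|\le2s\}$ costs $Cs\log n$. Together with (\ref{e-upHF}) and (\ref{e-red}) this gives

\begin{proposition}\label{p-HF}
$\cE^\pm_\HF=\cT-\cD+o(1)$.
\end{proposition}

\section{Calculations: Weak Magnetic Field}\label{s-weak}

Let $\kappa_0=\infty$; any number of Landau levels may be occupied. Take $\delta=\kappa^{1/2}$. By (\ref{e-nd}), (\ref{e-f}) and (\ref{e-y}),
\[
f_\delta-f_0\le C\kappa^{-1/2},\qquad\nu\le C/(n\kappa),\qquad\int(y+\nu f_\delta)\db k\le C/\kappa .
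\]
So (\ref{e-corr}) gives $\cI(\{R^{-1}\le|k|\le R\})\ge-o(1)$, while $\cI(\{|k|\le R^{-1}\})\ge-C/R$. Hence

\begin{proposition}\label{p-weak}
Estimate $(\ref{e-goal})$ holds if $\kappa_0=\infty$.
\end{proposition}

\section{Calculations: Strong Magnetic Field}\label{s-strong}

In this section $\kappa_0=0$. In view of (\ref{e-foldy}), the aim is to estimate $\int k_3^2y\db k$ by $t$ with a constant close to $1$.

\subsection{Approach by the Pauli Principle}

Let $\kappa\ge n^{-1/3}$ and $\delta=\kappa n^{-1/10}$, so that (\ref{e-smalld}) holds. On the range of $P=P_\delta$ one has $|D_3|\le2\kappa$. For $|k_3|\ge2\kappa^{1/2}$ it follows that $f_\delta=0$, and that $Q$ can be replaced by $\Theta=1(|D_3|\ge\kappa^{1/2})$ in the definition of $y$. Further,
\[
k_3P\sfe_{-k}\Theta=P\sfe_{-k}D_3\Theta-PD_3\sfe_{-k}\Theta,\qquad
\kappa\Theta\le D_3^2\Theta\le(1-\kappa)^{-1}(A-\tau)_+ .
\]
Applying (\ref{e-pauli}) to both terms, we get
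\[
\int_{|k_3|\ge2\kappa^{1/2}}k_3^2y\db k\le\frac{n_\delta}n\cdot\frac{(1+2\kappa^{1/2})^2}{1-\kappa}\,t=(1+o(1))t .
\]
The zone $\{|k|\le R,\ |k_3|\le2\kappa^{1/2}\}$ costs $o(1)$. Now (\ref{e-corr}) and (\ref{e-foldy}) give (\ref{e-goal}).

\subsection{Approach by Localization}

Let $\kappa<n^{-1/3}$. Here the local density will be controlled by the Coulomb energy. Fix a small $\eta>0$; constants may depend on it. Put
\[
\ell=n^{1/50},\qquad s=\ell^{-1/2},\qquad\cV=\int_{|k_3|\le s}v_\Lambda S\db k\ge0 .
\]

\pt Take a real $\zeta\in C_0^\infty(0,1)$ with $\int\zeta^2=1$, and let $m(\xi)=\ell|\hat\zeta(\ell\xi)|^2$. This function is even, and $\int m\db\xi=1$. Let $\tilde S=m*S$, the convolution being in $k_3$. By translation invariance,
\[
\tilde S(k)=N_\ell^{-1}\|\tilde X_k\psi\|^2,\qquad
\tilde X_k=\sum_j\zeta(z_j/\ell)e^{ik\cdot x_j}-{\rm const},\qquad N_\ell=N\ell/L .
\]

Put $w=\bigl(1-C_0(\ell|k|)^{-1}\bigr)v_\Lambda\,1(|k_3|\ge2s)\ge0$. I claim that for large $C_0$ one has $m*w\le v_\Lambda$ for $|k_3|>s$, and $m*w\le\frac12v_\Lambda$ for $|k_3|\le s$.

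In the first case the shifts $|\xi|\le|k|/2$ give at most
$v_\Lambda\bigl(1+C(\ell|k|)^{-1}\bigr)\bigl(1-C_0(2\ell|k|)^{-1}\bigr)$.
The other shifts have mass $O((\ell|k|)^{-5})$, while $\sup w\le(\ell|k|)^4v_\Lambda(k)$. In the second case only the shifts $|\xi|\ge s$ contribute. Their mass is $o(1)$, and the shifted $w$ does not exceed $v_\Lambda(k)$. This proves the claim.

Since $\int(v_\Lambda-w)\db k\le Cs\log n$ and $f_0\ge0$,
\begin{equation}
\cI(\bR^3)\ge\frac14\cV+\frac12\int w(\tilde S-1)\db k-o(1).
\label{e-slide}
\end{equation}

\pt Divide the slab $\{0<z<\ell\}$ into equal boxes of height $\ell$ with square bases of side $\asymp\ell^{-2}$. Let $\bar N$ be $n$ times the volume of a box. Call a box \emph{bad} if it contains more than $(1+\eta)\bar N$ electrons. Let $\beta N_\ell$ be the expected number of electrons in bad boxes.

Fix a Schwartz function which majorizes the indicator of the unit cube, has integral at most $1+\eta/2$, and has a compactly supported Fourier transform. Rescaling and periodizing it, we get a majorant $\vartheta$ of a box. Its spectrum lies in $\{|k_3|\le s,\ v_\Lambda\ge c\ell^{-4}\}\cup\{0\}$. Put $Z=\sum_j\vartheta(x_j)-n\int\vartheta$. If the box is bad, it contains at most $CZ^2/\bar N$ electrons. The mean of $\langle Z^2\rangle$ over the positions of the box is $n\int|\hat\vartheta|^2S\db k\le C\bar N^2\ell^4\cV/n$. So for a suitable position of the grid
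\begin{equation}
\beta\le C\ell^4\cV/n .
\label{e-beta}
\end{equation}

\pt Let $\theta_j=1$ if the $j$-th electron lies in a box which is not bad, and $\theta_j=0$ otherwise. For $|k_3|\ge2s$ put
\[
u=\ell^{-1/2}1_{(0,\ell)},\qquad u_k=\zeta(z/\ell)e^{ik_3z}u,\qquad
Y_k=\sum_j\theta_je^{ik_\perp\cdot x_{j\perp}}\,|u_k\rangle\langle u|_j ,
\]
where the last factor acts in $z_j$. These factors preserve the transverse coordinates and the set of electrons in the slab. Hence they commute with all $\theta_i$, and
\begin{align*}
[Y_k^*,Y_k]&=\sum_j\theta_j\bigl(|u\rangle\langle u|-|u_k\rangle\langle u_k|\bigr)_j,\\
[\tilde X_k^*,Y_k]&=\sum_j\theta_j\bigl(|\zeta(z/\ell)^2u\rangle\langle u|-|u_k\rangle\langle u_k|\bigr)_j .
\end{align*}
The first commutator has expectation at most $N_\ell$. In the second one, replacing $\theta_j$ by $1$ changes the expectation by at most $C\beta N_\ell$.

Let $\bE$ be the mean over the longitudinal momentum $p$ of one electron. After this replacement the real part of the expectation, divided by $N_\ell$, is
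\[
\bE\int_0^1\!\!\int_0^1\zeta(\sigma)^2\cos\bigl(p\ell(\sigma-\sigma')\bigr)d\sigma\,d\sigma'
-\bE|\hat\zeta(\ell(p-k_3))|^2\ge1-C\ell^2\bE p^2-O(n^{-\infty}).
\]
Indeed, $|\hat\zeta(\ell(p-k_3))|\le1$, and it is $O(n^{-\infty})$ unless $|p|\ge s$.

Put $y=N_\ell^{-1}\|Y_k^*\psi\|^2$. By (\ref{e-unc}) with $\lambda=1$ and by (\ref{e-p2}),
\[
\tilde S\ge1-g(y)-C\beta-C\ell^2n^{-2/3}(1+t).
\]
Both $\Lambda\ell^4/n$ and $\Lambda\ell^2n^{-2/3}$ tend to $0$. So (\ref{e-slide}) and (\ref{e-beta}) give
\begin{equation}
\cI(\bR^3)\ge-\frac12\int_{|k_3|\ge2s}v_\Lambda\,g(y)\db k-o(1+t).
\label{e-Ig}
\end{equation}

\pt Let $K\ge0$ be the periodized Gaussian with $\hat K(k_\perp)=e^{-|k_\perp|^2/\ell^2}$. Its width is much larger than the base of a box. Hence $\sum_j\theta_jK(x_\perp-x_{j\perp})\le(1+2\eta)n\ell$ for every configuration. Apply the Schur test at fixed transverse coordinates and a fixed set of electrons in the slab. For every $k'$ it gives
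\[
\int\hat K(k_\perp-k')\,y\db k_\perp\le\frac{(1+2\eta)n\ell}{N_\ell}
\Bigl\langle\sum_j|u_k\rangle\langle u_k|_j\Bigr\rangle=(1+2\eta)\,n\,\bE\,m(p-k_3).
\]
The integral $\int_{|k_3|\ge2s}k_3^2m(p-k_3)\db k_3$ is $O(n^{-\infty})$ for $|p|\le s$. For $|p|>s$ it is at most $p^2+C\ell^{-2}=(1+o(1))(p^2-\kappa^2)$. Since $n\bE(p^2-\kappa^2)_+\le t$,
\begin{equation}
\int_{|k_\perp-k'|\le\ell^{1/2},\ |k_3|\ge2s}k_3^2y\db k\le(1+3\eta)t+o(1).
\label{e-disc}
\end{equation}

Cover the zone $\{|k_\perp|>\ell^{1/2},\ |k_3|\ge2s\}$ by such sets. In this zone we get
\[
\int v_\Lambda k_3^2y\db k\le C\ell^{-1}(1+t)\log n,\qquad
\int v_\Lambda k_3^{-2}\db k\le C\ell^{1/2}\log n .
\]
By the Cauchy inequality it contributes $o(1+t)$ to (\ref{e-Ig}). In the remaining zone use (\ref{e-disc}) with $k'=0$ and (\ref{e-foldy}). The result is $t+\cI(\bR^3)\ge-(1+4\eta)^{1/4}\Phi(0)-o(1)$. As $\eta$ is arbitrary, the two subsections together prove

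\begin{proposition}\label{p-strong}
Estimate $(\ref{e-goal})$ holds if $\kappa_0=0$.
\end{proposition}

\section{Calculations: Intermediate Magnetic Field}\label{s-int}

The first two subsections will also serve the upper estimate, so in them $0\le\kappa_0<\infty$.

\subsection{Wires and Cells}

\pt Put $r=\lceil n^{-2/3}/\kappa\rceil$ and $\kappa_*=r\kappa$. Then $\kappa_*\ge n^{-2/3}$ and $\kappa_*\to\kappa_0$. Let
\[
\sfN=bL^2/2\pi,\qquad m=\lfloor(\sfN/r)^{1/2}\rfloor,\qquad a=L/m .
\]
As $L\to\infty$, $a^2$ tends to $2\pi r/b=\kappa_*/(\pi n)$.

Let $\Pi_0$ be the projector onto the two-dimensional lowest Landau level. Its standard orthonormal basis $\lambda_j$, $j\in\bZ/\sfN\bZ$, satisfies, with $\xi_j=jL/\sfN$,
\begin{equation}
\Pi_0\sfe_{k_\perp}\lambda_j=e^{-|k_\perp|^2/4b}\,e^{ik_1(\xi_j+k_2/2b)}\,\lambda_{j+k_2L/2\pi}.
\label{e-LLL}
\end{equation}
For $\alpha\in a\{0,\dots,m-1\}^2$ define the \emph{wire}
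\[
\varphi_\alpha=(rm)^{-1/2}\sum_{j_0\le j<j_0+rm}e^{-ib\xi_j\alpha_2}\lambda_j,\qquad j_0=\lceil\alpha_1\sfN/L\rceil .
\]
The wires are orthonormal. Let $\Pi=\Pi_0$ if $r=1$, and let $\Pi$ project onto the span of the wires if $r>1$. Put $F_\alpha(k)=\langle\varphi_\alpha,\sfe_{k_\perp}\varphi_\alpha\rangle$. Then
\begin{equation}
|F_\alpha(k)-e^{ik_\perp\cdot\alpha}|\le Ca|k_\perp|,\qquad
|F_\alpha(k)|\le\|\Pi\sfe_{k_\perp}\varphi_\alpha\|\le C(1+a|k_1|)^{-1}.
\label{e-wire}
\end{equation}

The first estimate is immediate from (\ref{e-LLL}). The last one follows from the Gaussian factor if $r=1$ or $|k_1|\ge ba/2$. Otherwise, the shifted range of indices meets the ranges of at most two values of $\beta_1$. For each of them $\langle\varphi_\beta,\sfe_{k_\perp}\varphi_\alpha\rangle$ is a geometric sum, bounded by $C(1+|k_1a+2\pi rd|)^{-1}$, where $d\equiv(\beta_2-\alpha_2)/a \pmod m$ and $|d|\le m/2$. Summing the squares gives the claim.

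I will use (\ref{e-wire}) together with
\begin{equation}
\int v(k)(1+a|k_1|)^{-2}\db k_\perp\le C\log\bigl(2+(a|k_3|)^{-1}\bigr),\qquad\log(1/a)\le C\log n .
\label{e-log}
\end{equation}

\pt Fix a large integer $M$. Choose $\Delta=2\pi m_3/L$ with $m_3\in M\bZ$, so that $M\Delta$ tends to $\kappa_*$ from below as $L\to\infty$. Put $\ell_0=2\pi/\Delta$ and $\ell=M\ell_0$. For $j\ge1$ let
\[
J_j=((j-1)\Delta,j\Delta]\cap\tfrac{2\pi}L\bZ,\qquad U_j(z)=(m_3L)^{-1/2}\sum_{\xi\in J_j}e^{i\xi z}.
\]
The translates of $\sqrt2\Re U_j$ and $\sqrt2\Im U_j$ by the points of $\ell_0\bZ/L\bZ$ form a real orthonormal basis of the functions with momenta in $\pm J_j$. I call them \emph{packets}, and these points their \emph{centers}. The \emph{hole} packets $u_h$ are those with $j\le M$. The \emph{particle} packets $u_p$ are those with $J_j\subset[\kappa_*+M^{-1},M]$.

Divide the $z$-circle into \emph{blocks} of length $\ell$, and the transverse torus into equal squares whose side tends to $M$ as $L\to\infty$. I use the following terms.
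\begin{itemize}
\item A \emph{tube} is a square times the circle, and a \emph{cell} is a square times a block.
\item A \emph{site} is a wire together with a block. Its orbitals are the $\varphi_\alpha\otimes u_p$ and $\varphi_\alpha\otimes u_h$ centered in the block. Exactly $2M^2$ of them are hole orbitals.
\item A \emph{pair} is a triple $i=(\alpha,p,h)$. It is \emph{short} if both packets are centered in the same block. A short pair belongs to one site and to one cell.
\end{itemize}
A cell has $\asymp n\ell$ sites, and $1\le\ell\le CM^2n^{2/3}$. Let $\epsilon_i^+$ and $\epsilon_i^-$ be the maximum and the minimum of $\xi^2-\xi'^2$ over the momenta $\xi$ of $u_p$ and $\xi'$ of $u_h$. They lie in $[M^{-2},M^2]$.

In the Fock space of a site let $|0\rangle$ be the state in which exactly the hole orbitals are filled. For a short pair $i$ of this site put
\[
|i\rangle=\sfa^*(\varphi_\alpha\otimes u_p)\,\sfa(\varphi_\alpha\otimes u_h)|0\rangle,\qquad o_i=|0\rangle\langle i| .
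\]
These operators are even, so those of different sites commute. Also $[o_i,o_j]=0$ always.

\subsection{Model Operator}

\pt Let $\epsilon>0$ be a diagonal matrix and $W\ge0$ a real matrix. Let $\sfb_i$ be bosonic annihilation operators. The harmonic oscillator
$\sum\epsilon_i\sfb_i^*\sfb_i+\frac12\sum W_{ij}(\sfb_i+\sfb_i^*)(\sfb_j+\sfb_j^*)$
has the ground state energy
\[
\cR(\epsilon,W)=\tfrac12\Tr(E-\epsilon),\qquad E=(\epsilon^2+2\epsilon^{1/2}W\epsilon^{1/2})^{1/2}.
\]
Its ground state is Gaussian, and the covariance of the $\sfb_i+\sfb_i^*$ is $\Gamma=\epsilon^{1/2}E^{-1}\epsilon^{1/2}$. Since $E\ge\epsilon$, one has $0<\Gamma\le1$. So the variational principle gives
\begin{equation}
|\cR(\epsilon,W)-\cR(\epsilon,W')|\le\tfrac12\|W-W'\|_1 .
\label{e-lip}
\end{equation}
I also need the formula, valid for matrices $X>0$ and $c$,
\begin{equation}
\Tr\bigl((X+cc^*)^{1/2}-X^{1/2}\bigr)=\frac1\pi\int_0^\infty\Tr\log\bigl(1+c^*(X+\omega^2)^{-1}c\bigr)\,d\omega .
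\label{e-det}
\end{equation}
It shows that the left-hand side decreases as $X$ increases.

\pt Let $\hat\phi\in C_0^\infty(\bR^3\setminus0)$ be real and even, with $\hat\phi^2<v$. Define $\Phi_\phi$ by (\ref{e-Phi}) with $\hat\phi^2$ in place of $v$. Then $\sup_\phi\Phi_\phi=\Phi$. On the space of all pairs consider the real matrix
\begin{equation}
V=\frac1n\int\hat\phi(k)^2\,|c_k\rangle\langle c_k|\db k,\qquad
c_k(\alpha,p,h)=e^{ik_\perp\cdot\alpha}\langle u_p,e^{ik_3z}u_h\rangle .
\label{e-V}
\end{equation}
For a cell $Q$ let $V_Q$ be the compression of $V$ to the short pairs of $Q$.

\begin{proposition}\label{p-model}
Let $V'$ be either the compression of $V$ to all short pairs, or $\bigoplus_QV_Q$. Then $\|V'\|\le C$. As first $L\to\infty$, then $n\to\infty$, and then $M\to\infty$,
\[
L^{-3}\Tr V'\to\int\hat\phi^2S_{\kappa_0}\db k,\qquad
L^{-3}\Bigl(\cR(\epsilon^\pm,V')-\tfrac12\Tr V'\Bigr)\to-\Phi_\phi(\kappa_0).
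\]
\end{proposition}

\begin{proof}
(i) Consider $V$ first. The matrices $\epsilon^\pm$ are also diagonal in the momentum representation, and $a\to0$. So the vectors $c_k$, $k\in\operatorname{supp}\hat\phi$, are orthogonal with respect to any weight which is a function of $\epsilon^\pm$. Also $\|c_k\|^2\le nL^3$. Hence $\|V\|\le\max\hat\phi^2$, and by (\ref{e-det})
\[
L^{-3}\cR(\epsilon^\pm,V)=\frac1{2\pi}\int\!\!\int_0^\infty\log(1+\hat\phi^2\chi^\pm)\,d\omega\db k,\qquad
L^{-3}\Tr V=\frac1\pi\int\!\!\int_0^\infty\hat\phi^2\chi^\pm\,d\omega\db k .
\]
Here $\chi^\pm$ is given by (\ref{e-chi}) with $\kappa_*$ for $\kappa$, with $\epsilon^\pm=\epsilon+O(1/M)$ for $\epsilon$, and with $\kappa_*s+k_3$ restricted to the particle momenta. For $k_3\ne0$ it tends to $\chi_{\kappa_0}$ in $L^1(d\omega)$, and its norm there is at most $\pi$. So both limits hold for $V$.

(ii) By (\ref{e-lip}) it remains to prove $\|V-V'\|_1\le CM^{-1/4}L^3$, with $C$ independent of $M$. Let $\phi=\int\hat\phi\,e^{ik\cdot x}\db k$. Then $V=\int|c^y\rangle\langle c^y|\,dy$, the integral being over the torus, where
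\[
c^y(\alpha,p,h)=n^{-1/2}\bigl\langle u_p,\phi((\alpha,\cdot)-y)u_h\bigr\rangle .
\]
Let $\tilde c^y$ keep only the short pairs of the cell containing $y$. I estimate $\int\|c^y-\tilde c^y\|^2dy$, recalling that there are $nL^3$ couples $(\alpha,h)$.

A geometric sum gives $|\langle u_p,e^{ik_3z}u_h\rangle|\le C(1+d)^{-1}$ if the centers are at the distance $d\ell_0$. For given $h$ and $k_3$ only boundedly many sets $J_j$ contribute. So by (\ref{e-V}) the pairs which are not short give at most $CL^3M^{-1}\log M$.

By Bessel's inequality in $p$, the other deleted components give at most
\[
n^{-1}\sum_{\alpha,h}\int u_h(z)^2\int_{y\notin Q(\alpha,h)}\phi((\alpha,z)-y)^2\,dy\,dz ,
\]
where $Q(\alpha,h)$ is the cell containing $\alpha$ and the center $z_h$. The function $\phi$ decays rapidly, and $u_h^2\le C\ell_0^{-1}(1+|z-z_h|/\ell_0)^{-2}$. For all but a fraction $O(M^{-1/2})$ of the couples, $\alpha$ is at least $M^{1/2}$ away from the boundary of its square and $z_h$ is at least $M^{1/2}\ell_0$ away from the ends of its block. So this sum is at most $CM^{-1/2}L^3$.

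Since $\int\|c^y\|^2dy\le CL^3$, the matrix $\tilde V=\int|\tilde c^y\rangle\langle\tilde c^y|\,dy$ satisfies $\|V-\tilde V\|_1\le CM^{-1/4}L^3$. Both maps $V\mapsto V'$ contract the trace norm and fix $\tilde V$.
\end{proof}

\subsection{Lower Estimate}

Let $0<\kappa_0<\infty$ and $t\le C$. Then $r=1$. For fixed $M$ a site has a bounded number of orbitals.

\pt Replace $|A-\tau|$ by its minimum on each $\pm J_j$, and drop the orbitals which belong to no site. This bounds $L^3t$ from below by the expectation of a sum of non-negative site operators. Each of them has the eigenvalue $\epsilon_i^-$ on $|i\rangle$. Therefore, with $\epsilon=\epsilon^-$,
\begin{equation}
L^3t\ge\sum_{i\ \rm short}\epsilon_i\langle o_i^*o_i\rangle .
\label{e-kin}
\end{equation}
This holds however many excitations a region contains.

Magnetic translations act irreducibly on the lowest Landau level. So the compression of $\gamma$ to it is $\Pi_0\otimes\gamma(D_3)$, and
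\[
\frac b{2\pi}\int|\xi^2-\kappa^2|\,\bigl|\gamma(\xi)-1(|\xi|\le\kappa)\bigr|\db\xi\le t .
\]
Since $b\to\infty$, every site is in the state $|0\rangle$ with probability $1-o(1)$, uniformly over the sites. Consequently the matrix $\sigma_{ij}=\Re\langle[o_i,o_j^*]\rangle$, which is block diagonal with respect to sites, equals $1+o(1)$ in norm.

Let $X_\mu$ run through the operators $(2/nL^3)^{1/2}\hat\phi(k)\dG(\cos k\cdot x)$ and $(2/nL^3)^{1/2}\hat\phi(k)\dG(\sin k\cdot x)$, with one $k$ from each couple $\pm k$. Then $\sum_\mu\langle X_\mu^2\rangle=L^3\int\hat\phi^2S\db k$. Put $c_{i\mu}=\Re\langle[o_i,X_\mu]\rangle$.

Since $o_i$ is a polynomial of bounded size in creation and annihilation operators, $\|[o_i,\dG(f)]\|\le C\|f\|_\infty$. If the site of $i$ is in the state $|0\rangle$, then $\langle[o_i,\dG(f)]\rangle=\langle\varphi_\alpha\otimes u_p,f\,\varphi_\alpha\otimes u_h\rangle$, whatever the state of the other orbitals. By (\ref{e-wire}), uniformly in $i$ and $\mu$,
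\[
c_{i\mu}=(2/nL^3)^{1/2}\hat\phi(k)\bigl(\Re c_k(i)+o(1)\bigr)
\]
for the cosines, and the same with $\Im c_k(i)$ for the sines. There are $O(nL^3)$ indices $i$ and $O(L^3)$ indices $\mu$. Hence
\begin{equation}
\|cc^T-V'\|_1=o(L^3),
\label{e-ccV}
\end{equation}
where $V'$ is the compression of $V$ to short pairs.

\pt For finite families of bounded self-adjoint operators $T_i$, $T'_j$ one has
\begin{equation}
\sum_i\langle T_i^2\rangle+\sum_j\langle T_j'^2\rangle\ge\bigl\|\bigl(\langle \mathrm i[T_i,T'_j]\rangle\bigr)_{ij}\bigr\|_1 .
\label{e-heis}
\end{equation}
Indeed, orthogonal changes of the two families make this real matrix diagonal, and then (\ref{e-heis}) is a sum of Heisenberg inequalities.

Write $o_i=(q_i+\mathrm ip_i)/\sqrt2$ with self-adjoint $q_i,p_i$. Then $2\langle o_i^*o_i\rangle=\langle q_i^2+p_i^2\rangle-\sigma_{ii}$. Apply (\ref{e-heis}) to the families $(\epsilon_i^{1/2}p_i)$ and $(\epsilon_j^{1/2}q_j,X_\mu)$. The matrix of commutators is $(\tilde\epsilon,\sqrt2\,\epsilon^{1/2}c)$, where $\tilde\epsilon=\epsilon^{1/2}\sigma\epsilon^{1/2}$. With (\ref{e-kin}) this gives
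\[
L^3\Bigl(t+\frac12\int\hat\phi^2S\db k\Bigr)\ge
\frac12\Tr\Bigl(\bigl(\tilde\epsilon^2+2\epsilon^{1/2}cc^T\epsilon^{1/2}\bigr)^{1/2}-\tilde\epsilon\Bigr).
\]
One has $\tilde\epsilon>0$ and $\tilde\epsilon^2\le\theta^2\epsilon^2$ with $\theta=1+o(1)$. By (\ref{e-det}) the right-hand side is at least $\theta\,\cR(\epsilon,\theta^{-2}cc^T)$. By (\ref{e-lip}) and (\ref{e-ccV}) this is $\cR(\epsilon,V')+o(L^3)$.

By (\ref{e-f0}), $1-f_0\to S_{\kappa_0}$ locally uniformly. So Proposition \ref{p-model}, with $M\to\infty$, yields
\[
t+\frac12\int\hat\phi^2(S-1+f_0)\db k\ge-\Phi_\phi(\kappa_0)-o(1)\ge-\Phi(\kappa_0)-o(1).
\]
Choose $\hat\phi$ supported in $\{|k|\le R\}$ with $\int_{|k|\le R}(v-\hat\phi^2)\db k$ arbitrarily small. For large $n$ one has $\hat\phi^2\le v_\Lambda$, and the rest of $\cI(\{|k|\le R\})$ is estimated by $S\ge0$. This proves

\begin{proposition}\label{p-int}
Estimate $(\ref{e-goal})$ holds if $0<\kappa_0<\infty$.
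\end{proposition}

\section{Calculations: Upper Estimate}\label{s-up}

Let $0\le\kappa_0<\infty$. Fix $\phi$ and $M$; constants may now depend on them. Put $\epsilon=\epsilon^+$. A cell has volume $\asymp\ell$, so errors $o(\ell)$ per cell are admissible. Recall that $\ell\le Cn^{2/3}$.

\subsection{Trial State}

\pt Let $\Omega$ be the Slater determinant with the projector $P_*=\Pi\otimes1(|D_3|\le M\Delta)$. Choose $\Delta$ so that $\Tr P_*\le N$. The $o(L^3)$ missing electrons are added at the end, as in \ref{p-add}. I claim that
\begin{equation}
L^{-3}\langle H\rangle_\Omega\le\cT-\cD+o(1).
\label{e-ref}
\end{equation}
For $r=1$ the state $\Omega$ is the Fermi sea, and this is clear.

Let $r>1$. Then $\kappa_*\le2n^{-2/3}$, and $\cD=o(1)$ by (\ref{e-f0}). The kinetic energy density is at most $n\kappa_*^2=o(1)$, and the exchange term is non-positive. The direct term is $\frac n2\sum_{k_\perp\ne0}v\,|m^{-2}\sum_\alpha F_\alpha|^2$. By (\ref{e-LLL}), $F_\alpha=e^{ik_\perp\cdot\alpha}F_0\cdot(1+O(|k_1|/bL))$ with an error independent of $\alpha_2$, up to terms exponentially small in $L$. This error contributes $O(1/L)$. So only $k_\perp\in(2\pi/a)\bZ^2$ remain, and by (\ref{e-wire}) the direct term is at most $Cna^2\le C\kappa_*$. This proves (\ref{e-ref}).

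\pt For a cell $Q$ let $\Psi$ be the ground state of the model operator with the matrices $\epsilon$, $V_Q$. In this state
\[
4\langle\sfb_i^*\sfb_j\rangle=(\Gamma+\Gamma^{-1}-2)_{ij},\qquad
-4\langle\sfb_i\sfb_j\rangle=(\Gamma^{-1}-\Gamma)_{ij}.
\]
Since $\|V_Q\|\le C$, one has $\Gamma\ge1/C$. So both matrices lie between $0$ and $C(1-\Gamma)$. Jensen's inequality $(E^{-1})_{ii}\ge((E^2)_{ii})^{-1/2}$ gives $(1-\Gamma)_{ii}\le V_{ii}/\epsilon_i$. The sum of $V_{ii}$ over one site is at most $C/n$.

Let $\cN_\alpha$ be the number of bosons at the site $\alpha$ of $Q$, and $\cN=\sum\cN_\alpha$. By Wick's theorem,
\begin{equation}
\langle\cN_\alpha\rangle\le C/n,\qquad\langle\cN_\alpha(\cN_\alpha-1)\rangle\le C/n^2,\qquad\langle\cN^2\rangle\le C\ell^2 .
\label{e-mom}
\end{equation}
Let $\Psi'$ be the normalized projection of $\Psi$ onto the subspace where all $\cN_\alpha\le1$. Then $\|\Psi'-\Psi\|^2\le C\ell/n$. The state $\Psi'$ also satisfies (\ref{e-mom}), and in it $\cN$ is even.

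Replacing $\sfb_i^*$ by $o_i^*$ embeds this subspace isometrically into the fermionic Fock space of the cell. Thus $\Psi'$ becomes a fermionic state with exactly $2M^2$ electrons at every site.

Take the product of these states over all cells, leaving the other orbitals as in $\Omega$. In each tube the result is $\ell$-periodic in $z$. Finally, translate the tubes along $z$ by independent uniformly distributed distances.

\subsection{Its Energy}

\pt Let $P_*+\sum_Q\gamma_Q$ be the one-particle density matrix, for given translations. Each $\gamma_Q$ is a direct sum over sites. Each summand has trace $0$ and, by (\ref{e-mom}) and parity, trace norm at most $C/n$. Put
\[
\mathrm D(\gamma,\gamma')=\frac1n\int v\,\overline{\Tr\gamma\sfe_k}\,\Tr\gamma'\sfe_k\db k,\qquad
\mathrm X(\gamma,\gamma')=\frac1n\int v\Tr(\gamma\sfe_k\gamma'\sfe_{-k})\db k .
\]
Write $H$ in normal order with respect to $\Omega$, denoted by colons. The energy of the product state is
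\begin{equation}
\langle H\rangle_\Omega+\sum_Q\Bigl(\Tr D_3^2\gamma_Q+\langle I_Q\rangle\Bigr)
+\sum_Q(\mathrm D-\mathrm X)\Bigl(\gamma_Q,\ P_*+\frac12\sum_{Q'\ne Q}\gamma_{Q'}\Bigr),
\label{e-wick}
\end{equation}
where $I_Q=\frac1{2n}\int v\,{:}X_k^*X_k{:}\db k$, with $\sfe_k$ compressed to the orbitals of $Q$.

In the last sum the second argument lies between $-\Pi\otimes1(|D_3|\le M)$ and $\Pi\otimes1(|D_3|\le M)$. So by (\ref{e-wire}) and (\ref{e-log}) the terms $\mathrm X$ are $O(\ell n^{-1}\log n)$ per cell.

For $k_3=0$ one has $\Tr\gamma_Q\sfe_k=0$. Hence $\mathrm D(\gamma_Q,P_*)=0$, and the terms $\mathrm D$ between different tubes vanish after averaging over the translations.

Within one tube the terms $\mathrm D$ sum to at most $\frac12\mathrm D(\bar\gamma,\bar\gamma)$, where $\bar\gamma$ is the sum of its $\gamma_Q$. By periodicity $\Tr\bar\gamma\sfe_k$ vanishes unless $k_3\in(2\pi/\ell)\bZ$ and $0<|k_3|\le2M$. It is bounded by $CL(1+a|k_1|)^{-1}$. So $\mathrm D(\bar\gamma,\bar\gamma)\le CL\ell n^{-1}\log n=o(L)$.

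Thus the mean of the last sum in (\ref{e-wick}) is at most $o(\ell)$ per cell.

\pt Consider $\langle I_Q\rangle$. Let $\varpi$ project onto the packets of the block. The compressed $X_k$ equals
\[
\sum_{\alpha,\beta}\langle\varphi_\beta,\sfe_{k_\perp}\varphi_\alpha\rangle X_{\beta\alpha},\qquad
X_{\beta\alpha}=\dG\bigl(|\varphi_\beta\rangle\langle\varphi_\alpha|\otimes\varpi e^{ik_3z}\varpi\bigr),
\]
and it vanishes for $|k_3|>2M$. Since the number of electrons at each site is fixed, only two kinds of products contribute.

(a) The products ${:}X_{\beta\alpha}^*X_{\beta\alpha}{:}$, including $\alpha=\beta$. They act on at most $4M^2$ electrons, so they are bounded by $C$. Their expectation vanishes if both sites are in the state $|0\rangle$. By (\ref{e-mom}) it is therefore $O(n^{-1/2})$. Sum over $\beta$ by (\ref{e-wire}), integrate by (\ref{e-log}), and sum over the $O(n\ell)$ values of $\alpha$. The total is $O(\ell n^{-1/2}\log n)$.

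(b) The products ${:}X_{\alpha\alpha}^*{:}\,{:}X_{\beta\beta}{:}$ with $\alpha\ne\beta$. Compressed to the span of $|0\rangle$ and the $|i\rangle$,
\[
{:}X_{\alpha\alpha}{:}=\sum_{i=(\alpha,p,h)}\langle u_p,e^{ik_3z}u_h\rangle(o_i+o_i^*)+d_\alpha ,
\]
where $d_\alpha$ acts in the span of the $|i\rangle$ and $\|d_\alpha\|\le2$. The terms with one factor $d$ vanish by parity. Those with two such factors give $O(n^{-1}\langle\cN^2\rangle\log n)=o(\ell)$.

What remains is $\frac12\sum W_{ij}(o_i+o_i^*)(o_j+o_j^*)$, summed over pairs $i,j$ of different sites of $Q$. Here $W$ is defined like $V_Q$, but with $v$ in place of $\hat\phi^2$ and $F_\alpha(k)$ in place of $e^{ik_\perp\cdot\alpha}$. Introduce the bosonic operator
\[
H_Q=\sum_i\epsilon_i\sfb_i^*\sfb_i+\sum_{i,j}W_{ij}\Bigl(\sfb_i^*\sfb_j+\frac12\sfb_i\sfb_j+\frac12\sfb_i^*\sfb_j^*\Bigr).
\]
In the state $\Psi'$ the terms of the second sum with $i,j$ at the same site have a non-negative total. Hence
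\begin{equation}
\Tr D_3^2\gamma_Q+\langle I_Q\rangle\le\langle H_Q\rangle_{\Psi'}+o(\ell).
\label{e-HQ}
\end{equation}

\pt Only $M^{-1}\le|k_3|\le2M$ contribute to $W$. By (\ref{e-wire}) and (\ref{e-log}),
\begin{equation}
\Tr W\le C\ell\log n,\qquad\|W\|\le C\log n .
\label{e-W}
\end{equation}
For the second estimate, regard a vector as a family of operators $\zeta_\alpha$ from holes to particles. There are $\kappa_*L/\pi$ hole momenta, so $\int|\Tr e^{-ik_3z}\zeta_\alpha|^2\db k_3\le\kappa_*\|\zeta_\alpha\|_2^2$. The Cauchy inequality in $\alpha$ costs a factor $Cn\ell$, and $\ell\kappa_*\le C$.

Each of the three parts of $H_Q$ changes $\cN$ by a fixed number. Diagonalizing $W$ and using the Cauchy inequality, one gets from (\ref{e-W}) that $\|H_Q\Xi\|\le C\log n\,\|(\cN+\ell)\Xi\|$ for all $\Xi$. Therefore
\[
|\langle H_Q\rangle_{\Psi'}-\langle H_Q\rangle_\Psi|\le C\ell\,(\ell/n)^{1/2}\log n=o(\ell).
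\]

Next, $\langle H_Q\rangle_\Psi=\sum\epsilon_i\langle\sfb_i^*\sfb_i\rangle+\frac12\Tr W(\Gamma-1)$. Since $\Gamma\le1$, this can only increase when $v$ is replaced by $\hat\phi^2$ in $W$. By (\ref{e-wire}) the resulting matrix differs from $V_Q$ by $O(a\ell)$ in trace norm. So
\[
\langle H_Q\rangle_{\Psi'}\le\cR(\epsilon,V_Q)-\tfrac12\Tr V_Q+o(\ell).
\]
Sum over the cells and use (\ref{e-ref}), (\ref{e-wick}), (\ref{e-HQ}) and Proposition \ref{p-model}. Letting $M\to\infty$ and then $\hat\phi^2\uparrow v$, we obtain

\begin{proposition}\label{p-up}
If $0\le\kappa_0<\infty$, then $\cE^+\le\cT-\cD-\Phi(\kappa_0)+o(1)$.
\end{proposition}

\subsection{Main Theorem}

Let us return to the original units.

\begin{theorem}\label{t-main}
As $\rho\to\infty$, uniformly with respect to $B\in[0,\infty)$,
\begin{align*}
\cE^\pm(\rho,B)&=\cT-\cD-\rho^{5/4}\,\Phi\bigl(2\pi^2\rho^{3/4}/B\bigr)+o(\rho^{5/4}),\\
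\cE^\pm_\HF(\rho,B)&=\cT-\cD+o(\rho^{5/4}),
\end{align*}
with $\Phi$ given by $(\ref{e-Phi})$ and $(\ref{e-Phi0})$.
\end{theorem}

\begin{proof}
Every sequence $(\rho,B)$ with $\rho\to\infty$ has a subsequence along which $\kappa\to\kappa_0\in[0,\infty]$. Along it $\Phi(2\pi^2\rho^{3/4}/B)\to\Phi(\kappa_0)$, by \ref{p-Phi}. The lower estimate follows from (\ref{e-red}) and Propositions \ref{p-weak}, \ref{p-strong} and \ref{p-int}. The upper estimate is Proposition \ref{p-up} if $\kappa_0<\infty$, and (\ref{e-upHF}) if $\kappa_0=\infty$. The second formula is Proposition \ref{p-HF}.
\end{proof}

The theorem also gives the binding energy of order $B^{2/7}$ predicted in \cite{KO}.

\begin{corollary}
As $B\to\infty$,
\[
\inf_{\rho>0}\frac{\cE^\pm(\rho,B)}\rho=-\Bigl(\frac78+o(1)\Bigr)\Phi(0)\Bigl(\frac{3\Phi(0)}{32\pi^4}\Bigr)^{1/7}B^{2/7}.
\]
\end{corollary}

\begin{proof}
The Yukawa decomposition with $\Lambda=\rho^{1/3}$ and the inequality $S\ge0$ give $\cE^-\ge\cT-C\rho^{4/3}$ for all $\rho$. Also $\cT\ge c\min(\rho^3B^{-2},\rho^{5/3})$. So only $B^{1/2}\le\rho\le CB^{6/5}$ need be considered. There (\ref{e-DG}) applies, and $\cD/\rho=O(B^{1/5}\log B)$. Since $\Phi$ is bounded, the infimum is approached where $\rho\asymp B^{8/7}$, and there the argument of $\Phi$ tends to $0$. It remains to minimize $\frac43\pi^4\rho^2B^{-2}-\Phi(0)\rho^{1/4}$.
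\end{proof}

\begin{remark}
(i) I claim no rate for the remainder. For $B\ll\rho^{3/4}$ the theorem says only that the correlation energy is $o(\rho^{5/4})$.

(ii) For an atom with $Z^{4/3}\le B\le Z^3$ the typical density is $Z^{2/5}B^{6/5}$ \cite{LSY}. At this density the threshold $B\asymp\rho^{3/4}$ becomes $B\asymp Z^3$. This suggests that the Dirac energy is the leading part of the indirect energy in the whole range of magnetic Thomas--Fermi theory. I do not prove this here.
\end{remark}

\end{document}
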